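\documentclass[11pt]{amsart}
\usepackage{parskip,geometry,amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks

\newcommand\R{\mathbb{R}}
\newcommand\BB{\mathbb{B}}
\newcommand\BC{\mathbf{C}}
\newcommand\BA{\mathbf{A}}
\newcommand\CK{\mathcal{K}}
\newcommand\CP{\mathcal{P}}
\newcommand\CS{\mathcal{S}}
\newcommand\CW{\mathcal{W}}
\newcommand\CH{\mathcal{H}}
\newcommand\G{\mathcal{G}}
\newcommand\sH{\mathsf{H}}
\newcommand\sD{\mathsf{D}}
\newcommand\sI{\mathsf{I}}
\newcommand\sN{\mathsf{N}}
\newcommand\del{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
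\numberwithin{equation}{section}

\begin{document}

\title[Optimal regularity near classical cones of density 5/2]{Optimal Regularity of Stable Codimension One Integral Varifolds near Classical Cones of Density 5/2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minter proved that a stable codimension one integral $n$-varifold without triple junctions, if close to a classical cone of density $5/2$, consists of one- and two-valued $C^{1,\alpha}$ graphs with a common $C^{1,\alpha}$ boundary $\Gamma$, for some small $\alpha$. We determine the optimal regularity. The graphs are $C^{1,1/2}$ up to $\Gamma$, and $\Gamma$ is $C^3$ with log-Lipschitz third derivatives. The varifold is made of real-analytic sheets near every point of $\Gamma$ outside a closed set of dimension at most $n-2$, which is empty if $n=2$. For each $n\geq 3$ we construct examples in which branch points accumulate on $\Gamma$, and in which neither the exponent $1/2$ nor the log-Lipschitz modulus can be improved.

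The main ingredient is a boundary regularity theory for two-valued solutions of elliptic equations, which we derive from interior estimates in two more dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When finitely many minimal hypersurfaces meet in equilibrium along a common boundary, $C^{1,\alpha}$ regularity implies analyticity (\cite{KNS}, \cite{Kru14}). For this reason the value of $\alpha$ is unimportant in a result such as Simon's $\epsilon$-regularity theorem for the triple junction (\cite{Sim93}). The situation changes when the tangent cone has a half-hyperplane of multiplicity two. The nearby sheet may then be branched, and it is not clear how much regularity survives at the common boundary. We settle this question at the lowest density at which it arises, namely $5/2$.

As in \cite{MW} and \cite{Min21}, let $\CS_2$ be the class of integral $n$-varifolds $V$ of finite mass in $B_2^{n+1}$, $n\geq2$, with $0\in\spt\|V\|$, such that:
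\begin{enumerate}
\item[$(\CS1)$] $V$ is stationary;
\item[$(\CS2)$] the regular part of $V$ is stable in every ball in which the singular set has dimension at most $n-7$ (is empty, if $n\le 6$);
\item[$(\CS3)$] $V$ has no triple junction singularities.
\end{enumerate}
Fix a cone $\BC=\sum_{i=1}^Nq_i|H_i|$, where $H_i=\{(s\tau_i,y):s>0,\ y\in\R^{n-1}\}$, the $\tau_i\in\R^2$ are distinct unit vectors, and the $q_i$ are positive integers with $\sum q_i\tau_i=0$ and $\sum q_i=5$. Then $N\geq3$ and $q_i\in\{1,2\}$. Let $\nu_i\in\R^2$ be a unit normal to $\tau_i$. Given an $\R^2$-valued function $\gamma$ of $y$, put
$$\Gamma=\{(\gamma(y),y)\},\qquad \Omega_i=\{(s,y):s>\gamma(y)\cdot\tau_i\}.$$
For a $q_i$-valued function $u_i$ on $\Omega_i$, let $\mathbf v(u_i)$ be the varifold of the graph $\{(s\tau_i+u_i(s,y)\nu_i,y)\}$, counted with multiplicity. Our starting point is the following theorem.

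\begin{theorem}[Minter, {\cite[Theorem A]{Min21}}]\label{thm:minter}
There are $\alpha=\alpha(n)\in(0,1/2)$ and $\epsilon=\epsilon(\BC)>0$ with the following property. Suppose that $V\in\CS_2$ and
\begin{equation}\label{E:hyp}
2+\tfrac18\leq\frac{\|V\|(B_1^{n+1})}{\omega_n}\leq3-\tfrac18,\qquad E_V^2:=\int_{B_1^{n+1}}\dist^2(\,\cdot\,,\spt\|\BC\|)\,d\|V\|<\epsilon .
\end{equation}
Then $V=\sum_i\mathbf v(u_i)$ in $B^{n+1}_{1/2}$, for some $\gamma\in C^{1,\alpha}$ and some $q_i$-valued functions $u_i$ with $\|u_i\|_{C^{1,\alpha}(\overline\Omega_i\cap B_{1/2})}\leq CE_V$. Each graph is stationary over $\Omega_i$, all of its boundary values lie on $\Gamma$, and $\Gamma=\{\Theta_V=5/2\}$ in $B^{n+1}_{1/2}$.
\end{theorem}

Our main result is the sharp form of this statement.

\begin{thmx}\label{thm:A}
There are $\epsilon>0$ and $C$, depending only on $\BC$, such that if $V\in\CS_2$ satisfies \eqref{E:hyp}, then the following hold.
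\begin{enumerate}
\item[(i)] Writing $(u_i)_a$ for the average of the values of $u_i$,
$$\|u_i\|_{C^{1,1/2}(\overline\Omega_i\cap B_{1/4})}+\|(u_i)_a\|_{C^{1,1}(\overline\Omega_i\cap B_{1/4})}\leq CE_V.$$
\item[(ii)] $\|\gamma\|_{C^3(B^{n-1}_{1/4})}\leq CE_V$, and for $y,y'\in B^{n-1}_{1/4}$,
$$|D^3\gamma(y)-D^3\gamma(y')|\leq CE_V\,|y-y'|\log\frac1{|y-y'|}.$$
In particular, $\Gamma$ is $C^{3,\beta}$ for every $\beta<1$.
\item[(iii)] If $\BC_{\mathbf p}$ is the tangent cone at $\mathbf p\in\Gamma\cap B^{n+1}_{1/4}$, then
$$\dist(\mathbf p'-\mathbf p,\spt\|\BC_{\mathbf p}\|)\leq CE_V|\mathbf p'-\mathbf p|^2\qquad\text{for all }\mathbf p'\in\spt\|V\|\cap B^{n+1}_{1/4}.$$
\item[(iv)] Let $\Sigma$ be the set of points of $\Gamma\cap B^{n+1}_{1/4}$ near which $V$ is not a sum of real-analytic hypersurfaces-with-boundary. Then $\dim_\CH\Sigma\leq n-2$, and $\Sigma=\emptyset$ if $n=2$.
\end{enumerate}
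\end{thmx}

The set $\Sigma$ is relatively closed, and it contains every point of $\Gamma\cap B_{1/4}^{n+1}$ which is a limit of branch points. The next theorem shows that such points exist as soon as $n\geq3$, and that the regularity of $u_i$ and of $\gamma$ in Theorem \ref{thm:A} is optimal.

\begin{thmx}\label{thm:B}
Let $n\geq3$ and suppose that $q_1=2$. For every small $\epsilon>0$ there is a $V\in\CS_2$ satisfying \eqref{E:hyp}, with tangent cone $\BC$ at $0$, such that:
\begin{enumerate}
\item[(i)] the closure of the branch set meets $\Gamma$ in an $(n-3)$-dimensional plane through $0$;
\item[(ii)] for $\beta>1/2$, the function $u_1$ is not $C^{1,\beta}$ in any neighbourhood of $0$;
\item[(iii)] $\displaystyle\limsup_{y\to0}\frac{|D^3\gamma(y)-D^3\gamma(0)|}{|y|\log(1/|y|)}>0$. In particular, $\Gamma$ is not $C^{3,1}$.
\end{enumerate}
\end{thmx}

Behind these results is a linear theorem. Write $B_r^+=\{(t,y)\in B_r^n:t>0\}$ and $T_r=B^n_r\cap\{t=0\}$.

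\begin{thmx}\label{thm:C}
Let $w$ be a symmetric two-valued harmonic function on $B_1^+$, of class $C^{1,\beta}_{\rm loc}$ for some $\beta>0$. Suppose that $w$ extends continuously by zero to $T_1$. Then $w/t$, and hence $w$, is $C^{1,1/2}$ up to $T_1$, and
$$\|w/t\|_{C^{1,1/2}(B^+_{1/2})}\leq C(n)\|w\|_{L^2(B_1^+)}.$$
\end{thmx}

The last section of \cite{Min21} poses four questions. They concern the optimal exponent (Q1), the existence of branch points accumulating on $\Gamma$ (Q2), boundary regularity for two-valued harmonic functions (Q3), and the dimension of the set of such accumulation points (Q4). They are answered by Theorems \ref{thm:A}(i), \ref{thm:B}(i), \ref{thm:C} and \ref{thm:A}(iv), respectively.

\textbf{Remark:} In the stratification statements \cite[Theorem B]{Min21} and \cite[Theorem D]{KW}, the set $\Gamma$ is described as smoothly embedded. Theorem \ref{thm:B} shows that this cannot be read as $C^\infty$ when $n\geq3$.

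\subsection{Contextual Overview of Junctions and Branch Points}

Analyticity of unbranched junctions is due to Kinderlehrer--Nirenberg--Spruck \cite{KNS} for three sheets, and to Krummel \cite{Kru14} in general. In the interior, Simon--Wickramasekera \cite{SW16} showed that a stationary two-valued $C^{1,\alpha}$ graph is $C^{1,1/2}$, has a $C^{1,1}$ average, and has a branch set of dimension at most $n-2$. Krummel--Wickramasekera \cite{KW} proved that this branch set is rectifiable. The structure theory of Minter--Wickramasekera \cite{MW}, which builds on \cite{Wic14}, makes these results available for $\CS_2$.

Theorem \ref{thm:minter} was extended to classical cones of density $Q+1/2$ in \cite{Min22}, again as a multi-valued $C^{1,\alpha}$ statement. The boundary regularity of the blow-ups used in \cite{Min21} is proved in \cite{MinC}. It relies on properties inherited from the varifolds, none of which is assumed in Theorem \ref{thm:C}. More recent work concerns branch points with planar tangent cones (\cite{KMW}, \cite{Luc}, \cite{Sta}) and stable immersions and their limits (\cite{MX}, \cite{WZ}). To our knowledge, Theorem \ref{thm:minter} has remained the best regularity result along a junction of density $5/2$.

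\subsection{The Present Work}

We take Theorem \ref{thm:minter} as given, and from then on use only stationarity. The argument applies to junctions of any number of one- and two-valued sheets (Theorem \ref{thm:junction}).

It may be surprising that $\Gamma$ is much smoother than the sheets which it bounds. There are two reasons. First, the symmetric part $w$ of a two-valued sheet enters the balancing condition on $\Gamma$ only through the square of its gradient. Second, $w$ vanishes to order $5/2$, rather than $3/2$, where branch points reach the boundary. The model is $w=\pm t\operatorname{Im}(y_1+iy_2)^{3/2}$. It forces a Neumann problem with data of size $|y|^3$, whose solution has boundary values of size $|y|^4\log(1/|y|)$.

Several of our tools are borrowed. Viewing $w/t$ as an axially symmetric function in $n+2$ dimensions is a classical device of potential theory (see \cite{Wei}). The frequency function is Almgren's \cite{Alm}, in the form given by Garofalo--Lin \cite{GL} and adapted to two-valued functions in \cite{SW16}. The polynomial approximation in Section \ref{sec:schauder} follows Campanato \cite{Cam}. Fixing a branch set by a threefold symmetry, as we do in Section \ref{sec:examples}, is an idea from \cite{SW07} and \cite{Kru19}.

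\section{Notation and Preliminaries}

\subsection{Basic Notation}

Points of $\R^n$ are written $X=(t,y)$, and $e_t$ is the first coordinate vector. For $Z\in\{t=0\}$ we put $B_r^+(Z)=Z+B_r^+$. The polynomials of degree at most $k$ are denoted by $\CP_k$. We fix an exponent $\alpha>0$ smaller than those in Theorems \ref{thm:minter} and \ref{thm:SW}. For a ball or half-ball $B$ of radius $r$, let
$$|F|_B=\sup_B|F|+r^\alpha[F]_{\alpha;B},\qquad |F|_r=|F|_{B_r^+}.$$
Unless stated otherwise, large constants $C$ and small constants $\delta$ depend only on $n$, $\BC$ and $\alpha$. Classical estimates for single-valued solutions of elliptic equations (\cite{GT}) are used freely.

\subsection{Two-Valued Functions}

We use the definitions of \cite{SW16} and \cite{Min21}, and write $\G$ for the distance between unordered pairs. A two-valued function is written $u=u_a\pm u_s$, and is \emph{symmetric} if $u_a=0$. For a symmetric $C^1$ function $w$, expressions which are even in $(w,Dw)$, such as $|w|$ and $Dw\otimes Dw$, are single-valued. Put
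$$\CK_w=\{|w|=|Dw|=0\}.$$
On a half-ball we also put $\CK_w^\circ=\CK_w\cap\{t>0\}$ and
$$d(w)=\min\{1,\dist(0,\CK^\circ_w)\}.$$

On a simply connected open set which misses $\CK_w$ we have $w=\pm\phi$ for a $C^1$ function $\phi$, called a \emph{selection}. Along a line segment a $C^1$ selection always exists: choose one on each interval of the complement of $\CK_w$, and extend by zero. The modulus of continuity of $Dw$ controls that of $D\phi$ on convex sets. Indeed, if a continuous path $\xi$ stays within distance $M$ of $\{\pm\xi(0)\}$, then $|\xi-\xi(0)|\leq3M$.

We say that $w$ \emph{solves} $\dv(ADw)=0$ if its local selections off $\CK_w$ are weak solutions. Coefficient matrices are always symmetric. A bounded sequence in $C^{1,\alpha}$ has a subsequence converging in $C^1$. In that case the equation passes to the limit when the coefficients converge uniformly, and limits of points of $\CK_{w_k}$ lie in the set $\CK$ of the limit function.

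\subsection{Some Known Regularity Results}

Besides Theorem \ref{thm:minter}, we use the following two theorems.

\begin{theorem}[Simon--Wickramasekera]\label{thm:SW}
There is $\alpha_0(n)\in(0,1/2)$ such that for each $\alpha\in(0,\alpha_0)$ the following hold on $B_1\subset\R^n$.
\begin{enumerate}
\item[(a)] If $|A-I|_{B_1}\leq\delta$ and a symmetric $w\in C^{1,\alpha}$ solves $\dv(ADw)=0$, then $\|w\|_{C^{1,\alpha}(B_{1/2})}\leq C\|w\|_{L^2(B_1)}$.
\item[(b)] If moreover $A=I$, then $w\in C^{1,1/2}_{\rm loc}$, and either $w\equiv0$ or $\dim_\CH\CK_w\leq n-2$.
\item[(c)] If a two-valued $u$ has stationary graph and $\|u\|_{C^{1,\alpha}(B_1)}\leq\delta$, then $\|u\|_{C^{1,1/2}(B_{1/2})}\leq C\|u\|_{C^{1,\alpha}(B_1)}$, and either $u_s\equiv0$ or $\dim_\CH\CK_{u_s}\leq n-2$.
\end{enumerate}
\end{theorem}

See \cite[Lemmas 3.2 and 4.1, Theorems 7.1, 7.4 and 8.10]{SW16}. The estimates are also collected in \cite[Section 2]{KW} and \cite[Section 2]{Min21}.

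\begin{theorem}[Krummel, {\cite[Theorem 1]{Kru14}}]\label{thm:krummel}
Let $M_1,\dots,M_q$, $q\geq3$, be distinct embedded $C^{1,\alpha}$ hypersurfaces with a common boundary in an open subset of $\R^{n+1}$. They may intersect away from the boundary. Suppose that $\sum\theta_k|M_k|$ is stationary for some positive integers $\theta_k$. Then the $M_k$ and their boundary are real-analytic near each boundary point at which they are not all tangent to one hyperplane.
\end{theorem}

\subsection{Junctions and Their Equations}\label{sec:junctions}

Here and in Theorem \ref{thm:junction}, the cone $\BC$ need only satisfy $N\geq3$, $q_i\in\{1,2\}$ and $\sum q_i\tau_i=0$. We flatten $\Omega_i$ by a shear, writing
\begin{equation}\label{E:shear}
f_i(t,y)=u_i(t+\gamma(y)\cdot\tau_i,\,y)=a_i(t,y)\pm w_i(t,y),
\end{equation}
with $w_i\equiv0$ if $q_i=1$. We regard $\gamma$ as a function on $B_1^+$ which is independent of $t$.

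\begin{defn}
A \emph{junction} consists of functions $\gamma,a_i,w_i\in C^{1,\alpha}(\overline{B_1^+})$, with $a_i=\gamma\cdot\nu_i$ and $w_i=0$ on $T_1$, such that each $u_i$ has stationary graph and
\begin{equation}\label{E:balance}
\sum_i\frac{q_i}2(\eta_i^++\eta_i^-)=0\quad\text{on }\Gamma.
\end{equation}
Here $\eta_i^\pm$ are the inward unit conormals given by the two values of $Df_i$. The \emph{size} of the junction is $E=|D\gamma|_1+\sum_i(|Da_i|_1+|Dw_i|_1)$.
\end{defn}

Cut off with a function of $t$, and use the continuity of $Df_i$ up to $T_1$. This shows that the first variation of $\mathbf v(u_i)$ along a vector field $Y$ is $-\frac{q_i}2\int_\Gamma(\eta_i^++\eta_i^-)\cdot Y$. Hence \eqref{E:balance} says exactly that $\sum\mathbf v(u_i)$ is stationary. Restricting a junction to $B_r^+(Z)$ and rescaling does not increase its size.

Put
$$U=(D\gamma,Da_1,\dots,Da_N),\qquad S_i=Dw_i\otimes Dw_i,\qquad S=(S_1,\dots,S_N).$$
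We write $O_k$ for a power series in the entries of $(U,S)$, convergent near $0$, all of whose terms have degree at least $k$.

\begin{lemma}\label{lemma:equations}
A junction of small size satisfies
\begin{equation}\label{E:system}
\Delta a_i=\dv F_i,\quad \dv(A_iDw_i)=0\quad\text{in }B_1^+,\qquad \sum_iq_i(\del_ta_i)\nu_i=h\quad\text{on }T_1,
\end{equation}
where $F_i$, $A_i$ and $h$ are fixed functions of $(U,S)$ of the form
\begin{equation}\label{E:structure}
F_i=O_2,\qquad A_i=I+O_1,\qquad h=\tfrac12\sum_iq_i(\del_tw_i)^2\tau_i+O_2.
\end{equation}
\end{lemma}

\begin{proof}
We have $Du_i=LDf_i$, where $Lp=(p_t,\,p_y-p_tD(\gamma\cdot\tau_i))$. The shear has Jacobian one, so the minimal surface equation becomes $\dv G(Df_i)=0$ with $G(p)=L^TLp/\sqrt{1+|Lp|^2}$. Variations in the direction $\nu_i$ give the first equation on all of $B_1^+$. Subtracting the equations of the two local sheets gives the second. Explicitly,
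$$F_i=Da_i-\tfrac12\sum_\pm G(Da_i\pm Dw_i),\qquad A_i=\tfrac12\int_{-1}^1D_pG(Da_i+sDw_i)\,ds.$$
The $\R^2$-component of $\eta_i^\pm$ is $(\tau_i+s\nu_i)/\sqrt{1+s^2}+O(|D\gamma|^2)$, where $s=\del_ta_i\pm\del_tw_i$. The boundary condition is the $\R^2$-component of \eqref{E:balance}.

These expressions are analytic and even in $Dw_i$, so they are power series in $(U,S)$. Their leading terms are as stated. For $F_i$, note that $G$ is odd, so that $F_i=0$ when $U=0$.
\end{proof}

The linear part of \eqref{E:system} decouples, as it does for the triple junction in \cite{Sim93}. Give $\R^N$ the inner product $\sum q_ib_ib_i'$. Since the $\nu_i$ span $\R^2$, the subspace $\mathcal R=\{(\xi\cdot\nu_i)_i:\xi\in\R^2\}$ is two-dimensional. Choose an orthonormal basis whose first two vectors are $(\xi^k\cdot\nu_i)_i$, $k=1,2$, and let $a^k$ be the components of $a=(a_i)$ in this basis. The boundary conditions on $T_1$ then read
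\begin{equation}\label{E:decouple}
\del_ta^k=\xi^k\cdot h\quad(k=1,2),\qquad a^k=0\quad(k\geq3),\qquad \gamma=a^1\xi^1+a^2\xi^2 .
\end{equation}

\subsection{Outline of the Proof of Theorem \ref{thm:A}}

At scales below $d(w_i)$, the function $w_i$ has a selection and linear theory applies. At scales above $d(w_i)$ we show instead that $w_i$ is small. Proposition \ref{prop:bootstrap} combines the two regimes: if $Dw_i$ decays like $r^{\sigma/2}$ down to the scale $d(w_i)$, then $U$ and $S$ are approximated by polynomials to order $r^\sigma$ at all scales.

We use this twice. With H\"older coefficients, compactness gives the decay for $\sigma=3/2$, and this is enough to make the $A_i$ Lipschitz. With Lipschitz coefficients, a frequency function gives the sharp decay, which corresponds to $\sigma=3$.

\section{Boundary Regularity of Two-Valued Solutions}

An \emph{$A$-solution} is a symmetric two-valued function $w\in C^1(B_1^+\cup T_1)$ which solves $\dv(ADw)=0$ in $B_1^+$ and vanishes on $T_1$. We split $A$ into blocks $A^{tt},A^{ty},A^{yt},A^{yy}$.

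\subsection{Conormal Coordinates}\label{sec:conormal}

Suppose that $\|A-I\|_{C^{0,\beta}}\leq\delta$, where $\beta\in\{\alpha,1\}$. Extend $b=(A^{ty}/A^{tt})|_{T_1}$ to $\R^{n-1}$ with comparable norm. Let $\varphi_t$ be a standard mollifier, and put
$$\Psi(t,y)=\big(t,\ y-t\,(\varphi_t*b)(y)\big).$$
Each first derivative of $t\,\varphi_t*b$ has the form $\int k(z)b(y-tz)\,dz$ with $k\in C_c^\infty$. Hence $\|\Psi-\mathrm{id}\|_{C^{1,\beta}}\leq C\delta$. Also $\Psi$ fixes $T_1$, and $\del_t\Psi=(1,-b)$ there.

In the new coordinates the coefficient matrix is $D\Psi\,A\,D\Psi^T/\det D\Psi$. It is within $C\delta$ of $I$ in $C^{0,\beta}$, and it satisfies
\begin{equation}\label{E:conormal}
A^{ty}=0\quad\text{on }\{t=0\}.
\end{equation}
Under \eqref{E:conormal}, the odd reflection of $w$ solves an equation whose coefficients are $C^{0,\beta}$ across $\{t=0\}$. Theorem \ref{thm:SW}(a) and a covering therefore give
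\begin{equation}\label{E:schauder2}
|Dw|_{1/2}\leq C\|w\|_{L^2(B_1^+)}
\end{equation}
for every $A$-solution $w\in C^{1,\alpha}(\overline{B_1^+})$ with $|A-I|_1\leq\delta$.

\subsection{The Lifted Frequency Function}

Let $m=n+2$, and write $\BB_r$ for balls in $\R^m=\R^3\times\R^{n-1}$. The \emph{lift} of $w$ is
$$v(x,y)=\frac{w(|x|,y)}{|x|}.$$
It is defined off the \emph{axis} $\{x=0\}$, which has codimension three. We say that $(x,y)$ lies over $(|x|,y)$. Note that $\int_{\BB_r}v^2=4\pi\int_{B_r^+}w^2$.

\begin{lemma}\label{lemma:frequency}
Suppose that $\|A-I\|_{C^{0,1}}\leq\delta$ and that \eqref{E:conormal} holds. Let $w$ be an $A$-solution which is locally $C^{1,1/2}$ in $B_1^+$. If $X_0\in\BB_{3/4}$ lies over a point of $\CK_w^\circ$, then
$$\int_{\BB_r(X_0)}v^2\leq Cr^{m+3}\int_{B_1^+}w^2\qquad\text{for }0<r\leq1/8.$$
\end{lemma}

\begin{proof}
\textbf{Step 1: The lifted equation.} By the symmetry of $A$,
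$$\dv\big(t^2AD(w/t)\big)=\dv(tADw-wAe_t)=-w\dv(Ae_t).$$
With $\hat x=x/|x|$, this says that $\dv(\BA Dv)=Wv$, where
$$\BA=\begin{pmatrix}A^{tt}I_3&\hat xA^{ty}\\ A^{yt}\hat x^T&A^{yy}\end{pmatrix},\qquad W=-\frac{\dv(Ae_t)}{|x|}.$$
By \eqref{E:conormal} we have $\|\BA-I\|_{C^{0,1}}\leq C\delta$. Also $|W|\leq C/|x|$.

We claim that for each Lipschitz vector field $Y$, the divergences of
\begin{equation}\label{E:fields}
v^2Y,\qquad v\BA Dv,\qquad R=(\BA Dv\cdot Dv)Y-2(Y\cdot Dv)\BA Dv
\end{equation}
are given by the product rule, as distributions on all of $\BB_1$.

We first cross $\CK_w$, as in \cite{SW16}. Selections of $w$ are locally $W^{2,2}$ off $\CK_w$. Test the equation for $D_kw$ with $\zeta^2\operatorname{sgn}(D_kw)(|D_kw|-s)_+$, where $\zeta\in C_c^\infty(B_1^+)$. This function vanishes near $\CK_w$, and the resulting integrands do not depend on the selection. Letting $s\downarrow0$ shows that $\zeta|D^2w|$ is square integrable on $B_1^+\setminus\CK_w$. Off the axis, the fields \eqref{E:fields} are continuous and vanish over $\CK_w$. Truncating their components shows that they are in $W^{1,1}_{\rm loc}$ there, with derivative zero almost everywhere over $\CK_w$.

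We now cross the axis. Since $w$ is $C^1$ and vanishes on $T_1$, the function $v$ is locally bounded and $|x||Dv|=|Dw-(w/t)e_t|\to0$ locally uniformly as $x\to0$. Hence the fields are $o(|x|^{-2})$, and their divergences are $O(|x|^{-2})$, which is integrable. A cut-off at distance $s$ from the axis produces an error $s^{-1}\cdot o(s^{-2})\cdot s^3=o(1)$. This proves the claim.

\textbf{Step 2: Monotonicity.} Let $X_0$ be any point of $\BB_1$. After an affine change of variables we may assume that $X_0=0$ and $\BA(0)=I$. Let $\varrho$ be the distance to the transformed axis, and let $\mathbf n=X/|X|$. Put $\kappa=\BA\mathbf n\cdot\mathbf n$ and $Y=\BA X/\kappa$. Then $Y\cdot\mathbf n=|X|$ and $DY=I+O(|X|)$. Define
$$\sH=r^{1-m}\int_{\del\BB_r}\kappa v^2,\qquad \sD=r^{2-m}\int_{\BB_r}\BA Dv\cdot Dv,\qquad \sI=\sD+r^{2-m}\int_{\BB_r}Wv^2 .$$
Extend $|v|$ from $\BB_r$ to a function in $W^{1,2}(\R^m)$, and apply Hardy's inequality on the three-dimensional slices. Together with the Poincar\'e inequality, this gives
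\begin{equation}\label{E:hardy}
\int_{\BB_r}(\varrho^{-2}+r^{-2})v^2\leq Cr^{m-2}(\sD+\sH).
\end{equation}
The divergence theorem for $v^2X/(\varrho+s)$, with $s\downarrow0$, gives the same bound for $\int_{\del\BB_r}v^2/\varrho$. Therefore
\begin{equation}\label{E:ID}
|\sI-\sD|\leq Cr(\sD+\sH),\qquad|\sI'-\sD'|\leq C(\sD+\sH).
\end{equation}
Next, $\dv R=(m-2)\BA Dv\cdot Dv+O(|X|)(|Dv|^2+|Wv||Dv|)$. Apply the divergence theorem to $v\BA Dv$, to $v^2\BA X$ and to $R$, and use \eqref{E:hardy}. We find that $\sH$ is locally absolutely continuous and that, for almost every $r$,
\begin{gather*}
\sI=r^{2-m}\int_{\del\BB_r}v\,\BA Dv\cdot\mathbf n,\qquad \sH'=\frac{2\sI}r+O(\sH),\\
\sD'=2r^{2-m}\int_{\del\BB_r}\kappa^{-1}(\BA Dv\cdot\mathbf n)^2+O(\sD+\sH).
\end{gather*}

Let $r_*$ be a small fixed multiple of the distance from $X_0$ to $\del\BB_1$. For $r\leq r_*$, \eqref{E:ID} gives $\sI\geq-Cr\sH\geq-\sH/2$ and $\sD+\sH\leq2(\sI+\sH)$. Where $\sH>0$, put $\sN=\sI/\sH$. The Cauchy--Schwarz inequality gives $\sI'\geq2\sI^2/(r\sH)-C(\sI+\sH)$. Hence
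\begin{equation}\label{E:monotone}
e^{Cr}(\sN+1)\ \text{is non-decreasing},\qquad(\log\sH)'=\frac{2\sN}r+O(1).
\end{equation}
Since $\sH'\geq-C\sH$, positivity of $\sH$ passes to larger radii. By \eqref{E:monotone} it also passes to smaller radii. So on $(0,r_*]$ the function $\sH$ is either identically zero or everywhere positive. As $\BB_1$ is connected, the second alternative holds at every centre unless $w\equiv0$.

\textbf{Step 3: Conclusion.} We may assume that $w\not\equiv0$. If $X_0$ lies over $\CK_w^\circ$, the local $C^{1,1/2}$ regularity gives $\sH(r)=O(r^3)$ as $r\to0$. By \eqref{E:monotone}, $\sN(0+)\geq3/2$, and so $\sN(r)\geq3/2-Cr$. Thus $\sH(r)\leq C(r/s)^3\sH(s)$ for $r\leq s\leq r_*$. Integrating in $r$ and $s$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:lipschitz}
Suppose that $\|A-I\|_{C^{0,1}}\leq\delta$, and let $w\in C^{1,\alpha}(\overline{B_1^+})\cap C^{1,1/2}_{\rm loc}(B_1^+)$ be an $A$-solution. Then:
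\begin{enumerate}
\item[(i)] $|Dw|_r\leq Cr^{3/2}|Dw|_1$ whenever $d(w)\leq r\leq1$.
\end{enumerate}
If $w\not\equiv0$ on $B^+_{1/2}$, then also:
\begin{enumerate}
\item[(ii)] Let $X_0\in B^+_{1/2}\cup T_{1/2}$ and $\mathfrak h(r)=r^{-n}\int_{B_r(X_0)\cap B_1^+}w^2$. The limit $\mu=\lim_{r\to0}\frac{\log\mathfrak h(r)}{2\log r}$ exists. Every sequence $r_k\to0$ has a subsequence along which $\mathfrak h(r_k)^{-1/2}w(X_0+r_k\,\cdot)$ converges locally in $C^1$, up to the boundary if $X_0\in T_{1/2}$. The limit is non-zero, is homogeneous of degree $\mu$, and solves the equation with constant matrix $A(X_0)$.
\item[(iii)] $\dim_\CH(\CK_w\cap T_{1/2})\leq n-2$. If $n=2$, then each point of $\CK_w\cap T_{1/2}$ is isolated in $\CK_w$.
\end{enumerate}
\end{prop}

\begin{proof}
The conclusions are unaffected by the change of variables of Section \ref{sec:conormal}, so we work in coordinates in which \eqref{E:conormal} holds.

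For (i) we may assume that $r$ is small. Then $\CK_w^\circ$ meets $B_{2r}^+$, and Lemma \ref{lemma:frequency} gives $\int_{B^+_{2r}}w^2\leq Cr^{n+5}|Dw|_1^2$. Now apply \eqref{E:schauder2} on $B_{2r}^+$.

For (ii), suppose first that $X_0\in T_{1/2}$. A block diagonal linear change of variables makes $A(X_0)=I$. By \eqref{E:monotone}, $\sH(\lambda r)/\sH(r)\to\lambda^{2\sN(0+)}$ as $r\to0$, for each $\lambda>0$. Hence $\mathfrak h(\lambda r)/\mathfrak h(r)\to\lambda^{2\mu}$ with $\mu=\sN(0+)+1$. By \eqref{E:schauder2}, the rescalings subconverge to an $I$-solution for which $\mathfrak h(\lambda)=\lambda^{2\mu}$. For this solution Step 2 has no error terms and $\sN$ is constant. Equality therefore holds in the Cauchy--Schwarz inequality, which gives homogeneity. At an interior point, use the same argument with $w$, $n$ and $0$ in place of $v$, $m$ and $W$.

For (iii), normalise $A(X_0)=I$ as above. The odd reflection of a boundary limit $w_\infty$ is then harmonic, so $\dim_\CH\CK_{w_\infty}\leq n-2$ by Theorem \ref{thm:SW}(b). Suppose that $\CH^s(\CK_w\cap T_{1/2})>0$ for some $s>n-2$. Then at some $X_0\in T_{1/2}$ there are radii $r_k\to0$ with $\CH^s_\infty(\CK_w\cap \overline B_{r_k}(X_0))\geq cr_k^s$ and $c>0$. Hausdorff content is upper semicontinuous under convergence of compact sets. Hence $\CH^s_\infty(\CK_{w_\infty})>0$, a contradiction.

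Finally, let $n=2$, and suppose that points $X_k\in\CK_w\setminus\{X_0\}$ converge to $X_0\in T_{1/2}$. Take $r_k=|X_k-X_0|$. Then $\CK_{w_\infty}$ contains a non-zero point, and hence a ray. This is again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}

Here $w$ is not known to be $C^1$ up to $T_1$, and we prove this first. The function $|w|$ is subharmonic and vanishes on $T_1$, so $|w|\leq Ct$ locally. Thus the lift $v$ is locally bounded, and it is a two-valued harmonic function off the axis. The axis is polar, so $\Delta v^2\geq2|Dv|^2$ as distributions on $\BB_1$.

The function $g_s=(|x|^2+s^2)^{-1/2}$ is superharmonic. For $0\leq\zeta\in C_c^\infty(\BB_1)$ we get
$$2\int\zeta g_s|Dv|^2\leq\int v^2\,(2D\zeta\cdot Dg_s+g_s\Delta\zeta),$$
and the right-hand side is bounded as $s\downarrow0$. So $|Dv|^2/|x|$ is locally integrable. On compact sets, the Cauchy--Schwarz inequality now gives
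$$s^{-2}\int_{\{|x|<s\}}|Dv|\leq C\Big(\int_{\{|x|<s\}}\frac{|Dv|^2}{|x|}\Big)^{1/2}\longrightarrow0 .$$
Off the axis, $|Dv|$ is subharmonic, because it is continuous and is subharmonic where it is positive. The last display allows us to remove a cut-off around the axis. Hence $|Dv|$ is subharmonic as a distribution on $\BB_1$, and so it is locally bounded. It follows that $w/t$ is locally Lipschitz up to $T_1$. Since $Dw=(w/t)e_t+tD(w/t)$, the function $w$ is an $I$-solution.

By Theorem \ref{thm:SW}(b), Lemma \ref{lemma:frequency} now applies. Normalise $\|w\|_{L^2(B_1^+)}=1$. For $X\in B^+_{1/2}\setminus\CK_w$, let $d=\min\{\dist(X,\CK_w^\circ),1/32\}$. The lemma and the subharmonicity of $v^2$ give $|v|\leq Cd^{3/2}$ on the ball of radius $d$ about a point over $X$.

On the convex set $B_d(X)\cap\{t>0\}$ the function $w$ has a selection. Its lift is bounded and harmonic off the axis, and so is harmonic across it. Therefore $|D^j(w/t)|\leq Cd^{3/2-j}$ on $B_{d/2}(X)\cap\{t>0\}$, for $j=0,1,2$. To bound the $C^{0,1/2}$ difference quotient of $D(w/t)$ at two points, use $j=2$ if one lies in the ball $B_{d/2}$ of the other, and $j=1$ otherwise. \qed

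\subsection{H\"older Coefficients}

\begin{lemma}\label{lemma:holder}
If $|A-I|_1\leq\delta$ and $w\in C^{1,\alpha}(\overline{B_1^+})$ is an $A$-solution, then $|Dw|_r\leq Cr^{3/4}|Dw|_1$ whenever $d(w)\leq r\leq1$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:C}, an $I$-solution on $B^+_{1/2}$ with $|w|\leq1$ and $Dw(0)=0$ satisfies $|w|\leq C_1|X|^2$ on $B^+_{1/4}$. Fix $\theta<1/4$ with $C_1\theta^2<\theta^{7/4}$. We claim that if $\delta$ is small and $d(w)\leq\delta$, then
$$\sup_{B_\theta^+}|w|\leq\theta^{7/4}\sup_{B_1^+}|w|.$$
Otherwise, take counterexamples with $\sup|w_k|=1$ and $\delta_k\to0$. By \eqref{E:schauder2} they subconverge in $C^1(\overline{B^+_{1/2}})$ to an $I$-solution with $Dw(0)=0$, which contradicts the choice of $\theta$.

Iterate the claim for as long as $d(w)\leq\delta\theta^k$. This gives $\sup_{B_r^+}|w|\leq Cr^{7/4}|Dw|_1$ for $r\geq d(w)$, and \eqref{E:schauder2} completes the proof.
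\end{proof}

\section{Polynomial Approximation along the Junction}\label{sec:schauder}

\subsection{Norms and a Linear Estimate}

Let $\sigma\in\{3/2,3\}$ and $\rho\in(0,1]$. For single-valued $F\in C^{0,\alpha}(\overline{B_1^+})$, define
$$\|F\|_{\sigma,\rho}=|F|_1+\sup_{\rho\leq r\leq1}r^{-\sigma}\inf_{P\in\CP_3}|F-P|_r,\qquad\|F\|_\sigma=\sup_{\rho>0}\|F\|_{\sigma,\rho}.$$
The truncation at $\rho$ makes the norm finite, which will let us absorb error terms. Directly from the definition,
\begin{equation}\label{E:trivial}
\|F\|_{\sigma,1}\leq2|F|_1,\qquad\|F\|_{\sigma,\rho/2}\leq8\|F\|_{\sigma,\rho},\qquad\|F(d\,\cdot)\|_{\sigma,\rho/d}\leq\|F\|_{\sigma,\rho}
\end{equation}
for $\rho\leq d\leq1$. Also, replacing $F(t,y)$ by $F(0,y)$ does not increase the norm.

\begin{lemma}\label{lemma:algebra}
With constants independent of $\rho$:
\begin{enumerate}
\item[(a)] $\|FG\|_{\sigma,\rho}\leq C\|F\|_{\sigma,\rho}\|G\|_{\sigma,\rho}$;
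\item[(b)] $|F-F(0)|_r\leq Cr\|F\|_\sigma$ for $0<r\leq1$;
\item[(c)] if $\|F\|_3<\infty$, there is $P^*\in\CP_2$, with coefficients bounded by $C\|F\|_3$, such that $|F-P^*|\leq C\|F\|_3|X|^3\log(e/|X|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalise the norms to be one, and let $P_r$ attain the infimum for $F$. If $r\leq s\leq2r$, the coefficients of degree $j$ of $P_r-P_s$ are $O(r^{\sigma-j})$. Hence those of $P_r$ are bounded by $C(1+\int_r^1s^{\sigma-j-1}ds)$. On $B_r^+$, the part of $P_r$ of degree $j$ therefore has size $O(r^{\min\{j,\sigma\}})$, with an extra factor $\log(e/r)$ if $j=\sigma=3$.

This gives (b). It also gives (c), with $P^*$ the limit of the part of $P_r$ of degree at most two.

For (a), let $Q_r$ be the polynomial for $G$. Then $|FG-P_rQ_r|_r\leq Cr^\sigma$. Each term of $P_rQ_r$ of degree at least four is a product of two non-constant parts. Its size is $O(r^2)$ if $\sigma=3/2$, and $O(r^4\log^2(e/r))$ if $\sigma=3$. Such terms may therefore be discarded.
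\end{proof}

\begin{lemma}\label{lemma:linear}
Let $\phi\in C^{1,\alpha}(\overline{B_1^+})$ and $F,g\in C^{0,\alpha}(\overline{B_1^+})$. Suppose that $\Delta\phi=\dv F$ in $B_1^+$, and that either $\phi=0$ on $T_1$ or $\del_t\phi=g$ on $T_1$. Then
$$\|D\phi\|_{\sigma,\rho}\leq C\big(|D\phi|_1+\|F\|_{\sigma,\rho}+\|g\|_{\sigma,\rho}\big),$$
where $C$ is independent of $\rho$, and $g=0$ in the first case. The same holds on full balls, with no boundary condition.
\end{lemma}

\begin{proof}
In the Neumann case, add to $F$ the divergence-free field $(g-F\cdot e_t)(0,y)\,e_t$. We may thus assume that $g=F\cdot e_t$. Let $e(r)=\inf_P|D\phi-DP|_r$, where $P$ ranges over $\CP_4$, and is required to vanish on $T_1$ in the Dirichlet case. We claim that for $\theta\leq1/2$,
\begin{equation}\label{E:iteration}
e(\theta r)\leq C\theta^4e(r)+C\inf_{P\in\CP_3}|F-P|_r .
\end{equation}

By scaling, take $r=1$. After subtracting the optimal $P$ from $\phi$, and $DP$ from $F$, we have $|D\phi|_1=e(1)$. Write $F=F_0+F_1$, where $F_0\in\CP_3$ is optimal. Let $\phi_1$ solve the problem with $F_1$ in place of $F$, and with zero values on the hemisphere. The energy and Schauder estimates give $|D\phi_1|_{3/4}\leq C|F_1|_1$.

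The function $\phi_0=\phi-\phi_1$ has a Laplacian in $\CP_2$, and has either zero boundary values or a normal derivative in $\CP_3$. These spaces are finite-dimensional, so every norm of these data is bounded by $C\sup_{B^+_{3/4}}|D\phi_0|$. Hence the same is true of $\|D\phi_0\|_{C^5(B^+_{1/2})}$. Taking for $P$ the quartic Taylor polynomial of $\phi_0$ proves \eqref{E:iteration}.

Now fix $\theta$ with $C\theta^4\leq\theta^3/2$, and iterate \eqref{E:iteration} over the scales $\theta^k\geq\rho$.
\end{proof}

\subsection{The Non-Linear Estimate}

\begin{prop}\label{prop:bootstrap}
Let $\sigma\in\{3/2,3\}$ and $M\geq1$. There are $\epsilon_1>0$ and $C$, depending also on $M$, with the following property. Suppose that a junction of size $E\leq\epsilon_1$ satisfies, for each $i$,
\begin{equation}\label{E:decay}
|Dw_i|_r\leq MEr^{\sigma/2}\qquad\text{whenever }d_i:=d(w_i)\leq r\leq1.
\end{equation}
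Then $\|U\|_\sigma\leq CE$ and $\|S\|_\sigma\leq CE^2$. If $d_i>0$ and $\phi_i$ is a selection of $w_i$ on $B^+_{d_i}$, then
\begin{equation}\label{E:selection}
|D\phi_i-D\phi_i(0)|_r\leq CEd_i^{\sigma/2-1}r\qquad\text{for }0<r\leq d_i.
\end{equation}
\end{prop}

\begin{proof}
Suppose for the moment that, for some $\rho$ and a small fixed $\eta>0$,
\begin{equation}\label{E:apriori}
\|U\|_{\sigma,\rho}+\|S\|_{\sigma,\rho}\leq\eta.
\end{equation}
By Lemma \ref{lemma:algebra}(a), the series in \eqref{E:structure} converge in this norm, and
\begin{equation}\label{E:series}
\|A_i-I\|_{\sigma,\rho}\leq C\eta,\qquad\|F_i\|_{\sigma,\rho}+\|h\|_{\sigma,\rho}\leq C\eta\|U\|_{\sigma,\rho}+C\|S\|_{\sigma,\rho}.
\end{equation}

We first estimate $S_i$. For $r\geq d_i$, \eqref{E:decay} gives $|S_i|_r\leq CE^2r^\sigma$. Suppose that $\rho<d_i$, and put $\phi=d_i^{-1}\phi_i(d_i\,\cdot)$. This function vanishes on $T_1$ and solves $\Delta\phi=\dv((I-A_i(d_i\,\cdot))D\phi)$. Lemma \ref{lemma:linear} and \eqref{E:trivial} give
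$$\|D\phi\|_{\sigma,\rho/d_i}\leq CEd_i^{\sigma/2}+C\eta\|D\phi\|_{\sigma,\rho/d_i}.$$
For small $\eta$ we conclude that
\begin{equation}\label{E:phi}
\|D\phi\|_{\sigma,\rho/d_i}\leq CEd_i^{\sigma/2}.
\end{equation}
Apply Lemma \ref{lemma:algebra}(a) to $D\phi\otimes D\phi$. For $\rho\leq r\leq d_i$ we obtain
$$\inf_{P\in\CP_3}|S_i-P|_r\leq CE^2d_i^\sigma(r/d_i)^\sigma=CE^2r^\sigma.$$
The powers of $d_i$ cancel, and so $\|S\|_{\sigma,\rho}\leq CE^2$.

Next, apply Lemma \ref{lemma:linear} to each component $a^k$, and recover $D\gamma$ from \eqref{E:decouple}. By \eqref{E:series},
$$\|U\|_{\sigma,\rho}\leq CE+C\eta\|U\|_{\sigma,\rho}+CE^2 .$$
Thus, for small $\eta$, \eqref{E:apriori} implies $\|U\|_{\sigma,\rho}+\|S\|_{\sigma,\rho}\leq C_1E$, with $C_1$ independent of $\rho$.

Take $\epsilon_1$ so small that $8C_1\epsilon_1\leq\eta$ and that \eqref{E:apriori} holds for $\rho=1$. By \eqref{E:trivial}, if \eqref{E:apriori} holds for $\rho$ then it holds for $\rho/2$. Hence it holds for every $\rho=2^{-k}$, and so do the estimates above. Finally, \eqref{E:selection} follows from \eqref{E:phi} and Lemma \ref{lemma:algebra}(b).
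\end{proof}

\section{Proof of Main Theorem}

\subsection{Interior Estimates}

We need a form of the $C^{1,1}$ estimate of \cite{SW16} for the average in which the symmetric part enters only quadratically. We begin with the unbranched case.

\begin{lemma}\label{lemma:unbranched}
Let $a+\phi$ and $a-\phi$ solve the minimal surface equation on $B_r$, with gradients bounded by one. Let $\lambda,\eta,\vartheta\leq1$. Suppose that $|a-\ell|\leq\lambda r$ for some affine $\ell$, that $|D\phi|\leq\eta$, and that $\osc D\phi\leq\vartheta$. Then on $B_{r/2}$,
$$r|D^2\phi|\leq C(\lambda+\vartheta),\qquad r|D^2a|\leq C(\lambda+\eta\vartheta).$$
\end{lemma}

\begin{proof}
We may take $r=1$ and $\vartheta\leq2\eta$. Each of $a\pm\phi$ is within $C(\lambda+\vartheta)$ of an affine function. Hence its second and third derivatives are bounded by $C(\lambda+\vartheta)$ on $B_{3/4}$. Write the two equations as $g_\pm:D^2(a\pm\phi)=0$, where $g_\pm=g(Da\pm D\phi)$ and $g(p)=I-p\otimes p/(1+|p|^2)$. Their sum is
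$$(g_++g_-):D^2(a-\ell)=-(g_+-g_-):D^2\phi .$$
The $C^1$ norm of the right-hand side is at most $C(\eta+\lambda)(\lambda+\vartheta)\leq C(\lambda+\eta\vartheta)$. The Schauder estimate completes the proof.
\end{proof}

\begin{lemma}\label{lemma:branched}
Let $u\in C^{1,\alpha}(B_1)$ be two-valued, with stationary graph. Suppose that
$$|Du_a-p|_{B_1}\leq\lambda,\qquad\sup_{B_1}|u_s|+|Du_s|_{B_1}\leq\eta,$$
where $p\in\R^n$, $|p|\leq\delta$ and $\lambda\leq\eta\leq\delta$. Then on $B_{1/2}$,
$$[Du]_{1/2}\leq C\eta,\qquad\Lip(Du_a)\leq C(\lambda+\eta^2),\qquad\Lip(Du_s\otimes Du_s)\leq C\eta^2 .$$
\end{lemma}

\begin{proof}
By a covering argument it suffices to prove the estimates on $B_{1/32}$. Rotate so that the plane of slope $p$ is horizontal, apply Theorem \ref{thm:SW}(c), and rotate back. This gives $[Du]_{1/2;B_{1/4}}\leq C\eta$. If $u_s\equiv0$ the rest is classical, so we assume that $\dim_\CH\CK_{u_s}\leq n-2$.

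Let $X_0\in\CK_{u_s}\cap B_{1/8}$, and let $\ell$ be the affine function tangent to $u$ at $X_0$. We claim that
\begin{equation}\label{E:quadratic}
|u_a-\ell|\leq C(\lambda+\eta^2)|X-X_0|^2\quad\text{on }B_{1/16}(X_0).
\end{equation}
Write the graph of $u$ as the graph of $\hat u$ over its tangent plane, with the origin at the point of tangency. Let $\hat X$ denote the coordinates of $(X,\ell(X))$ in this plane; it is an affine function of $X$. Order the values, so that $u^1\leq u^2$ and $\hat u^1\leq\hat u^2$. With $c=\sqrt{1+|D\ell|^2}$, we have
$$u^j(X)-\ell(X)=c\,\hat u^j(\hat X^j)\quad\text{for some }\hat X^j\text{ with }|\hat X^j-\hat X|\leq C\eta|X-X_0|^{3/2}.$$
Since $|D\hat u|\leq C\eta|X-X_0|^{1/2}$ between $\hat X$ and $\hat X^j$, it follows that
\begin{equation}\label{E:rotate}
|u_a(X)-\ell(X)-c\,\hat u_a(\hat X)|\leq C\eta^2|X-X_0|^2 .
\end{equation}
In particular, $\hat u_a$ is within $C(\lambda+\eta^2)$ of an affine function on $B_{1/10}$. Stationarity gives $\Delta\hat u_a=\dv F$, where
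$$F=\tfrac12\sum_j\big(1-(1+|D\hat u^j|^2)^{-1/2}\big)D\hat u^j,\qquad|F|_{B_r}\leq C\eta^3r^{3/2}.$$
Subtract the affine function, and apply the Schauder estimate. Then apply Lemmas \ref{lemma:linear} and \ref{lemma:algebra}(b) on full balls, with $\sigma=3/2$. As $\hat u_a$ and $D\hat u_a$ vanish at $0$, we get $|\hat u_a|\leq C(\lambda+\eta^2)|\hat X|^2$. Together with \eqref{E:rotate}, this proves \eqref{E:quadratic}.

Now let $X\in B_{1/32}\setminus\CK_{u_s}$ and $d=\min\{\dist(X,\CK_{u_s}),1/32\}$. Lemma \ref{lemma:unbranched} applies on $B_d(X)$, with $C(\lambda+\eta^2)d$ in place of $\lambda$, and with $C\eta d^{1/2}$ in place of both $\eta$ and $\vartheta$. It gives $|D^2u_a|\leq C(\lambda+\eta^2)$ and $|Du_s||D^2u_s|\leq C\eta^2$ at $X$. The functions $Du_a$ and $Du_s\otimes Du_s$ are continuous, and almost every line misses $\CK_{u_s}$. The Lipschitz bounds follow.
\end{proof}

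\subsection{Optimal Regularity of Junctions}

\begin{theorem}\label{thm:junction}
There is $\epsilon_2=\epsilon_2(\BC,\alpha)>0$ such that every junction of size $E\leq\epsilon_2$ has the following properties on $B^+_{1/16}\cup T_{1/16}$.
\begin{enumerate}
\item[(i)] $[Df_i]_{1/2}+\Lip(U)\leq CE$. Moreover $\G(Df_i(X),Df_i(Z))\leq CE|X-Z|$ when $Z\in T_{1/16}$.
\item[(ii)] $\|D\gamma\|_{C^2}\leq CE$ and $|D^3\gamma(y)-D^3\gamma(y')|\leq CE|y-y'|\log(1/|y-y'|)$.
\item[(iii)] Near each point of $\Gamma$ outside a closed set of dimension at most $n-2$, the varifold $\sum\mathbf v(u_i)$ is a sum of real-analytic hypersurfaces-with-boundary. If $n=2$, this set is empty.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: The coefficients are Lipschitz.} Let $Z\in T_{1/2}$, fix $i$, and put $d=\min\{\dist(Z,\CK_{w_i}^\circ),1/2\}$. By Lemma \ref{lemma:holder}, Proposition \ref{prop:bootstrap} applies on $B^+_{1/2}(Z)$ with $\sigma=3/2$. With $\phi_i$ a selection of $w_i$ on $B_d^+(Z)$, we obtain
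\begin{equation}\label{E:first}
\begin{aligned}
|U-U(Z)|_{B_r^+(Z)}&\leq CEr&&\text{for }r\leq1/2,\\
|Dw_i|_{B_r^+(Z)}&\leq CEr^{3/4}&&\text{for }d\leq r\leq1/2,\\
|D\phi_i-D\phi_i(Z)|_{B_r^+(Z)}&\leq CEd^{-1/4}r&&\text{for }r\leq d.
\end{aligned}
\end{equation}
In particular $\Lip(D\gamma)\leq CE$ on $T_{1/2}$. The estimates below can therefore be passed in either direction through the shear \eqref{E:shear}.

Let $X=(t,y)\in B^+_{1/4}$ and $Z=(0,y)$. Let $B\subset\Omega_i$ be the ball of radius $t/2$ about the image of $X$. It lies in the image of $B^+_{2t}(Z)$.
\begin{itemize}
\item If $d\leq2t$, rescale $B$ to the unit ball and apply Lemma \ref{lemma:branched}, with $\lambda=CEt$ and $\eta=CEt^{3/4}$. Here $\lambda+\eta^2\leq CEt$.
\item If $d>2t$, apply Lemma \ref{lemma:unbranched} on $B$, with $\lambda=CEt$, $\eta=CEd^{3/4}$ and $\vartheta=CEd^{-1/4}t$. Here $\lambda+\eta\vartheta\leq CEt$ and $\lambda+\vartheta\leq CEt^{3/4}$.
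\end{itemize}
In both cases,
\begin{equation}\label{E:whitney}
\Lip(Da_i)+\Lip(S_i)+[Df_i]_{1/2}\leq CE\quad\text{on }B_{t/8}(X).
\end{equation}
As $B^+_{1/4}$ is convex, $U$ and $S$ have Lipschitz constants at most $CE$ there. Hence $\|A_i-I\|_{C^{0,1}(B^+_{1/4})}\leq CE$. Also, $w_i$ is locally $C^{1,1/2}$ in $B^+_{1/4}$.

\textbf{Step 2: The sharp estimates.} Let $Z\in T_{1/8}$, and rescale $B^+_{1/8}(Z)$ to $B_1^+$. By Step 1, Proposition \ref{prop:lipschitz}(i) applies, and it gives \eqref{E:decay} with $\sigma=3$. By Proposition \ref{prop:bootstrap}, the rescaled junction satisfies
\begin{equation}\label{E:second}
\|U\|_3\leq CE,\qquad|Dw_i|_r\leq CEr^{3/2}\quad\text{for }d(w_i)\leq r\leq1.
\end{equation}
Together with \eqref{E:selection}, this gives $\G(Df_i(X),Df_i(Z))\leq CE|X-Z|$.

Now let $X=(t,y)$ and $X'$ be points of $B^+_{1/16}$. If $|X-X'|<t/8$, then \eqref{E:whitney} bounds the $C^{0,1/2}$ difference quotient of $Df_i$. Otherwise both points are within $9|X-X'|$ of $Z=(0,y)$, and we compare each of them with $Z$. This proves (i).

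By \eqref{E:second} and Lemma \ref{lemma:algebra}(c), for each $y\in T_{1/16}$ there is $P_y\in\CP_2$, with coefficients bounded by $CE$, such that
$$|D\gamma(z)-P_y(z)|\leq CE|z-y|^3\log(1/|z-y|)\qquad\text{for }|z-y|<1/8.$$
Let $r=|y-y'|$, and compare $P_y$ with $P_{y'}$ on the ball with diameter $[y,y']$. There $|D^j(P_y-P_{y'})|\leq CEr^{3-j}\log(1/r)$ for $j=0,1,2$. It follows successively that $D^{j+1}\gamma(y)$ exists and equals $D^jP_y(y)$, for $j=1,2$. The case $j=2$ of the same inequality then proves (ii).

\textbf{Step 3: Analyticity.} Consider those $i$ for which $w_i\not\equiv0$ on $B^+_{1/16}$. Let $\Sigma'$ be the set of points of $T_{1/16}$ which lie in the closure of one of the corresponding sets $\CK^\circ_{w_i}$. By Proposition \ref{prop:lipschitz}(iii), $\dim_\CH\Sigma'\leq n-2$, and $\Sigma'=\emptyset$ if $n=2$.

Near a point of $T_{1/16}\setminus\Sigma'$, every $w_i$ has a selection which is $C^{1,\alpha}$ up to the boundary. The varifold is then a sum of embedded $C^{1,\alpha}$ hypersurfaces with boundary $\Gamma$, and we merge any that coincide. They are not all tangent to one hyperplane, because $N\geq3$ and $E$ is small. Theorem \ref{thm:krummel} gives (iii).
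\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Theorem \ref{thm:minter}. We have $\gamma\cdot\nu_i=(u_i)_a(\gamma\cdot\tau_i,y)$ for each $i$, and the $\nu_i$ span $\R^2$. These identities and their derivatives give $\|\gamma\|_{C^{1,\alpha}}\leq CE_V$ when $E_V$ is small. Thus on each $B^+_{1/8}(Z)$ with $Z\in T_{1/3}$, the varifold defines a rescaled junction of size at most $CE_V$.

Theorem \ref{thm:junction} now gives (ii) and (iv). It also gives (i) within a fixed distance of $\del\Omega_i$, and Lemma \ref{lemma:branched} gives (i) elsewhere.

For (iii), the $C^1$ bounds suffice unless $\mathbf p'$ is close to $\mathbf p$. In that case, let $Z$ and $X$ be the parameters of $\mathbf p$ and $\mathbf p'$ on a sheet containing $\mathbf p'$. Choose a $C^1$ selection of $f_i$ along $[Z,X]$ which ends at the value corresponding to $\mathbf p'$. By Theorem \ref{thm:junction}(i), this selection and $\gamma$ differ from their affine approximations at $Z$ by at most $CE_V|X-Z|^2$. These approximations parametrise a half-hyperplane of $\mathbf p+\spt\|\BC_{\mathbf p}\|$, and $|X-Z|\leq C|\mathbf p'-\mathbf p|$.
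\end{proof}

\section{Construction of Branched Junctions}\label{sec:examples}

We now prove Theorem \ref{thm:B}. By taking products with $\R^{n-3}$, it suffices to treat $n=3$. We identify $y$ with a complex number, and put
$$\CW=\{t>0,\ 0<\arg y<2\pi/3\},\qquad\psi=t\operatorname{Im}y^{3/2}.$$
Then $\psi$ is positive and harmonic in $\CW$, and it vanishes on $\del\CW$. Let $\mathfrak D$ be the group of order six generated by the reflections in the two \emph{walls} $\{\arg y=0\}$ and $\{\arg y=2\pi/3\}$. In this section $\varepsilon>0$ is a small parameter.

\subsection{The Fixed Point Argument}

Given $\Lambda\geq1$, let $\mathcal X$ be the set of pairs $(a,\phi)$ with the following properties:
\begin{itemize}
\item $a\in C^{1,\alpha}(\overline{B_1^+};\R^N)$ is $\mathfrak D$-invariant, takes values in $\mathcal R$ on $T_1$, and satisfies $a(0)=0$, $Da(0)=0$ and $|Da|_1\leq\varepsilon$;
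\item $\phi\in C^{1,\alpha}(\overline{\CW\cap B_1})$ vanishes on $\del\CW$, is invariant under the element of $\mathfrak D$ which exchanges the walls, and satisfies $\|D\phi\|_{C^{0,\alpha}}\leq\Lambda\varepsilon$.
\end{itemize}
This set is convex, and it is compact in $C^1$.

For $(a,\phi)\in\mathcal X$, the gradient $D\phi$ vanishes on $\{y=0\}$. Hence $\pm\phi$ extends to a $\mathfrak D$-invariant symmetric function $w_1\in C^{1,\alpha}(\overline{B_1^+})$. Near a wall, the odd reflection of $\phi$ is a selection of $w_1$. Put $w_i=0$ for $i\geq2$, and define $\gamma$ by \eqref{E:decouple}. This determines $U$ and $S$, and hence $F_i$, $A_1$ and $h$. All of them are $\mathfrak D$-equivariant, and $h(0)=0$.

Fix a radial cut-off $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. We define a new pair $(\bar a,\bar\phi)$. First solve
$$\Delta\tilde a_i=\dv(\chi F_i)\ \text{ in }B_2^+,\qquad\tilde a\in\mathcal R\ \text{ and }\ \sum_iq_i(\del_t\tilde a_i)\nu_i=\chi h\ \text{ on }T_2,$$
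with $\tilde a=0$ on the hemisphere. By \eqref{E:decouple}, this is a collection of uniquely solvable scalar problems. By \eqref{E:structure}, $|D\tilde a|_1\leq C\Lambda^2\varepsilon^2$.

Put $\bar a=\tilde a-\tilde a(0)-t\,\del_t\tilde a(0)$. Since $h(0)=0$, the function $\bar a$ satisfies the same equations and the same conditions on $T_2$. By symmetry, $D\bar a(0)=0$. Also $|D\bar a|_1\leq\varepsilon$ if $\varepsilon$ is small in terms of $\Lambda$.

Next let $\bar A=I+\chi(A_1-I)$, so that $\|\bar A-I\|_{C^{0,\alpha}}\leq C\varepsilon$ once $\Lambda^2\varepsilon\leq1$. Let $\bar\phi$ solve $\dv(\bar AD\bar\phi)=0$ in $\CW\cap B_2$, with boundary values $\varepsilon\psi$. The maximum principle and the energy estimate give
\begin{equation}\label{E:close}
\bar\phi>0,\qquad\|\bar\phi-\varepsilon\psi\|_{W^{1,2}}\leq C\varepsilon^2 .
\end{equation}

We claim that $\|D\bar\phi\|_{C^{0,\alpha}(\CW\cap B_1)}\leq C_1\varepsilon$, with $C_1$ independent of $\Lambda$. Let $X_0=(t_0,0)$ with $0\leq t_0\leq1$, and let $r\leq1$. Let $\phi_0$ be the harmonic replacement of $\bar\phi$ in $\CW\cap B_r(X_0)$. The function $|\phi_0|$, extended by zero, is subharmonic in $B_r(X_0)$ and vanishes on the walls. Comparison with a harmonic function in the wedge $\{0<\arg y<2\pi/3\}$ shows that it decays like $|X-X_0|^{3/2}$. The Poincar\'e and Caccioppoli inequalities, together with the energy estimate for $\bar\phi-\phi_0$, then give
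$$\int_{\CW\cap B_{\theta r}(X_0)}|D\bar\phi|^2\leq C(\theta^4+\varepsilon^2)\int_{\CW\cap B_r(X_0)}|D\bar\phi|^2\qquad\text{for }0<\theta<1.$$
As $\alpha<1/2$, iteration yields $\int_{\CW\cap B_r(X_0)}|D\bar\phi|^2\leq C\varepsilon^2r^{3+2\alpha}$.

Now let $X=(t,y)\in\CW\cap B_1$. Since $\bar A$ is equivariant, the odd reflection of $\bar\phi$ across a wall is again a solution. Apply the Schauder estimate on $B_{|y|/2}(X)\cap\{t>0\}$. On the concentric ball of half the radius we get $|D\bar\phi|\leq C\varepsilon|y|^\alpha$ and $[D\bar\phi]_\alpha\leq C\varepsilon$. These bounds prove the claim.

Take $\Lambda=C_1$. Then $(a,\phi)\mapsto(\bar a,\bar\phi)$ maps $\mathcal X$ into itself. The map is continuous in $C^1$: uniform convergence of the data gives $W^{1,2}$ convergence of the solutions, and the solutions are bounded in $C^{1,\alpha}$. By Schauder's theorem there is a fixed point $(a,\phi)$, and it solves \eqref{E:system} on $B^+_{1/2}$.

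Reversing the proof of Lemma \ref{lemma:equations}, we see that the local sheets solve the minimal surface equation away from $\{y=0\}$. This set has codimension two, so a cut-off argument shows that each graph is stationary. The sum in \eqref{E:balance} is normal to $\Gamma$ and has zero $\R^2$-component, so it vanishes. We have therefore constructed a rescaled junction of size $O(\varepsilon)$.

Let $V$ be a fixed large dilation of $\sum\mathbf v(u_i)$, restricted to $B_2^{n+1}$. It is stationary, and $E_V=O(\varepsilon)$. Its mass ratio tends to $5/2$ as $\varepsilon\to0$, and its tangent cone at $0$ is $\BC$. The graphs for different $i$ are disjoint away from $\Gamma$. On the regular part of the $i$th graph, the normal component of $\nu_i$ is a positive Jacobi field, which gives $(\CS2)$. The density of $V$ takes only the values $1$, $2$ and $5/2$, which gives $(\CS3)$. Hence $V\in\CS_2$, and \eqref{E:hyp} holds for small $\varepsilon$.

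\subsection{Branching and Sharpness of the Exponent}

The proof of Theorem \ref{thm:junction} applies to this junction, with $d(w_1)=0$. Since $U(0)=0$, on a half-ball $B^+_{r_1}$ of fixed radius we have
\begin{equation}\label{E:example}
\begin{gathered}
\Lip(A_1)\leq C\varepsilon,\qquad A_1(0)=I,\qquad|Dw_1|_r\leq C\varepsilon r^{3/2},\\
U=P^*+O\big(|X|^3\log(1/|X|)\big),\qquad P^*\in\CP_2,\quad P^*(0)=0.
\end{gathered}
\end{equation}

By \eqref{E:close} and the Hopf lemma, $D\phi\neq0$ on the open walls. A $C^1$ selection of $w_1$ would therefore change sign exactly three times on a circle around $\{y=0\}$, which is impossible. So the branch set is the graph over $\{t>0,\ y=0\}$. This proves Theorem \ref{thm:B}(i).

Let $X_0=(t_0,0)$, with $t_0>0$ small. The matrix $A_1(X_0)$ commutes with $\mathfrak D$, so it has the form $\operatorname{diag}(c_1,c_2,c_2)$. Take a limit at $X_0$ as in Proposition \ref{prop:lipschitz}(ii), and stretch the $t$ variable. The modulus of the limit is then a positive homogeneous harmonic function on $\{0<\arg y<2\pi/3\}$ which vanishes on the walls. It must be a multiple of $\operatorname{Im}y^{3/2}$, and so $\mu=3/2$. Hence $w_1$ is not $O(|X-X_0|^{1+\beta})$ for any $\beta>1/2$. This proves Theorem \ref{thm:B}(ii).

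\subsection{Sharpness of the Logarithm}

We use the following form of Green's identity. Suppose that $\Delta b=\dv F$ in a cone $\mathcal C\subset\R^3$, and that $p$ is harmonic and homogeneous of degree $k$. The vector field $J=p(Db-F)-b\,Dp$ has divergence $-F\cdot Dp$. With $\mathbf n$ the outward unit normal, it follows that
\begin{equation}\label{E:green}
r^{2k+2}\frac d{dr}\Big(r^{-2k-2}\int_{\mathcal C\cap\del B_r}bp\Big)=\int_{\mathcal C\cap\del B_r}pF\cdot\mathbf n-\int_{\mathcal C\cap B_r}F\cdot Dp-\int_{\del\mathcal C\cap B_r}J\cdot\mathbf n .
\end{equation}

\textbf{Step 1: The leading term of $\phi$.} Take $\mathcal C=\CW$, $b=\phi$, $p=\psi$ and $F=(I-A_1)D\phi$. By \eqref{E:example}, $|F|\leq C\varepsilon^2|X|^{5/2}$, and the last integral in \eqref{E:green} vanishes. So the function $\mathfrak m(r)=r^{-7}\int_{\CW\cap\del B_r}\phi\psi$ satisfies $|\mathfrak m'|\leq C\varepsilon^2$. By \eqref{E:close},
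$$\mathfrak m(r_1)=\varepsilon\int_{\CW\cap\del B_1}\psi^2+O(\varepsilon^2).$$
Hence $\mathfrak m(0+)>0$ for small $\varepsilon$.

By \eqref{E:example}, the functions $r^{-5/2}\phi(r\,\cdot)$ are precompact in $C^1_{\rm loc}(\overline\CW)$. Every limit as $r\to0$ is harmonic, vanishes on $\del\CW$, and is bounded by $C|X|^{5/2}$. By separation of variables it is a multiple of $\psi$, and the multiple is determined by $\mathfrak m(0+)$. Hence, for some $c>0$,
\begin{equation}\label{E:angle}
(\del_tw_1)^2=c^2|y|^3\sin^2(\tfrac32\arg y)+o(|y|^3)\quad\text{on }\{t=0\}.
\end{equation}

\textbf{Step 2: A resonant Neumann problem.} By \eqref{E:example}, every series of type $O_2$ is a cubic polynomial in $X$, up to an error $O(|X|^{7/2})$. Consider the function $\sum_iq_i(\tau_1\cdot\nu_i)a_i$. Its boundary values are a linear function of $\gamma$, and its normal derivative is $\tau_1\cdot h$. There is a polynomial in $\CP_4$ with any prescribed Laplacian in $\CP_2$ and any prescribed normal derivative in $\CP_3$. After subtracting such a polynomial, \eqref{E:system} and \eqref{E:structure} leave us with a function $b$ satisfying
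\begin{equation}\label{E:b}
\Delta b=\dv F,\qquad F=O(|X|^{7/2}),\qquad\del_tb=(\del_tw_1)^2+O(|y|^{7/2})\ \text{ on }\{t=0\}.
\end{equation}
Apply \eqref{E:green} on the half-space, with the harmonic polynomial $p=8t^4-24t^2|y|^2+3|y|^4$. By \eqref{E:angle}, the right-hand side is
$$\int_{T_r}p\,\del_tb+O(r^{19/2})=\big(\tfrac13\pi c^2+o(1)\big)r^9.$$
Integrating, we obtain
\begin{equation}\label{E:log}
r^{-10}\int_{\del B_r\cap\{t>0\}}bp=-\big(\tfrac13\pi c^2+o(1)\big)\log(1/r).
\end{equation}

\textbf{Step 3: Conclusion.} By \eqref{E:example}, $Db$ equals a quadratic polynomial vector field up to an error $O(|X|^3\log(1/|X|))$. Test the equations $\operatorname{curl}Db=0$ and \eqref{E:b} with functions of $X/r$, and compare powers of $r$. This shows that the field is $DP$, where $P\in\CP_3$ is harmonic and even in $t$. Normalise $P(0)=b(0)$. Note that $P$ is orthogonal to $p$ on hemispheres.

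The functions
$$b_r=\frac{(b-P)(r\,\cdot)}{r^4\log(1/r)}$$
are uniformly Lipschitz on $B_1^+$. Let $b_0$ be a subsequential limit as $r\to0$. By \eqref{E:b}, it is harmonic with zero normal derivative on $T_1$. By \eqref{E:log}, it is not identically zero.

Suppose that Theorem \ref{thm:B}(iii) fails. By Taylor's theorem, $\gamma$ is then a cubic polynomial up to an error $o(|y|^4\log(1/|y|))$. The same is true of $b|_{\{t=0\}}$, and its cubic polynomial must be $P|_{\{t=0\}}$. Hence $b_0=0$ on $T_1$. A harmonic function with zero Cauchy data vanishes identically, and this contradiction completes the proof of Theorem \ref{thm:B}. \qed

\section{Concluding Remarks and Future Questions}

Theorem \ref{thm:A} bounds the dimension of $\Sigma$ by $n-2$, whereas in our examples it is $n-3$. The fact that $\Sigma$ is empty when $n=2$ suggests that the smaller number is the correct one, but we have not proved this.

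\begin{enumerate}
\item[(1)] Is $\dim_\CH\Sigma\leq n-3$ for all $n\geq3$?
\end{enumerate}

The difficulty lies at points where $w_i$ is modelled on $\pm\operatorname{Im}(y_1+it)^k$ with $k\geq3$. This function is unbranched, but we have not excluded nearby branch points of $w_i$.

We have used multiplicity two in an essential way, through the single linear equation for $w_i$. Our argument therefore does not cover the $Q$-valued sheets of \cite{Min22} when $Q\geq3$.

\begin{enumerate}
\item[(2)] What is the optimal regularity of the set of points of density $Q+1/2$ in the setting of \cite{Min22}, for $Q\geq3$?
\end{enumerate}

\end{document}
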